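# Exact solution of the boundary sinh-Gordon model, and the joint law of the maximum and minimum of the circular log-correlated field

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove Al. Zamolodchikov's conjecture that the partition function of the boundary sinh-Gordon model is the spectral determinant of the generalized Mathieu operator $-\partial_x^2+\kappa^2(e^{x/b}+e^{-bx})$. The result holds for every coupling $0<b\le1$ and gives the exact free energy. We also prove the Cao–Le Doussal formula for the joint moments of the chaos masses $\int e^{bX}$ and $\int e^{-bX}$ on the circle. For a class of smooth cutoffs, we then obtain the joint limit law of the maximum and minimum of $X$. The main tool is the Kupiainen–Rhodes–Vargas derivation of Ward identities by Gaussian integration by parts, applied here to a model that is not conformal.

## 1. Introduction

### 1.1 The model

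Let $(\zeta_k)_{k\ge1}$ be independent circular complex Gaussians with $\mathbb E|\zeta_k|^2=1/k$, and let $\zeta_{-k}=\bar\zeta_k$. Put
$$X(\theta)=\sum_{k\ne0}\zeta_ke^{ik\theta},\qquad X_r(\theta)=\sum_{k\neq0}r^{|k|}\zeta_ke^{ik\theta}.$$
The field $X$ has covariance $-2\log|e^{i\theta}-e^{i\theta'}|$. It is the boundary value of the Neumann free field in the disk, with its mean removed.

For $0<b<1$ define the Gaussian multiplicative chaos measures
$$M_\pm(d\theta)=\Gamma(1-b^2)\lim_{r\uparrow1}e^{\pm bX_r(\theta)-\frac{b^2}2\mathbb EX_r(\theta)^2}\,\frac{d\theta}{2\pi},$$
and write $M_\pm$ for their total masses. The limit holds weakly in probability, has no atoms, and does not depend on the regularization. Each negative moment of the regularized mass is bounded uniformly in $r$. See [RV, Sh] for these standard facts.

For $b=1$, the critical masses $M_\pm$ are the limits in probability of the subcritical ones as $b\uparrow1$ [APS, Po]. Throughout, $Q=b+1/b$.

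The **boundary sinh-Gordon model** weights the field $c+X$, where $c\in\mathbb R$ is the zero mode, by the interaction $\int\cosh b(c+X)$. With coupling $\mu>0$ and external field $\nu\in\mathbb C$, its partition function is
$$Z(\mu,\nu)=\frac1{2\pi}\int_{\mathbb R}e^{2\nu c}\;\mathbb E\exp\big(-\mu e^{bc}M_+-\mu e^{-bc}M_-\big)\,dc .$$

### 1.2 What was known

**One exponential.** The Fyodorov–Bouchaud formula [FB] was proved by Remy [Re], and by a different method by Chhaibi and Najnudel [CN]. It gives the law of each mass separately:
$$\mathbb E[M_\pm^{-u/b}]=\Gamma(1+bu),\qquad \operatorname{Re}u>-1/b. \tag{1}$$
The case $b=1$ follows by taking the limit.

**Two exponentials.** Here conformal invariance is lost, and there were two conjectures.

* Al. Zamolodchikov proposed, in unpublished notes, that $Z$ is a Wronskian of the generalized Mathieu equation studied in [Za]. The proposal is recorded with all constants by Lukyanov [Lu, §2.3, case $k=1$]. It is an instance of the ODE/IM correspondence of Dorey–Tateo [DT] and Bazhanov–Lukyanov–Zamolodchikov [BLZ], which was found at imaginary $b$.
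* Cao and Le Doussal [CLD, (10), (11), (25)] predicted the joint moments of $(M_+,M_-)$ and the joint law of the two extremes of $X$. They continue a Jack polynomial identity, non-rigorously, to a negative Jack parameter and a non-integer number of particles. For the extremes they also use the freezing–duality conjecture.

To my knowledge, neither conjecture had been proved for any $b\in(0,1]$. Jack expansions apply directly to integer moments at imaginary $b$ [FLS, BRV]. For real $b$, only finitely many positive integer moments exist.

Rigorous work on the bulk sinh-Gordon model concerns its construction [GGV], free energy bounds [BOW], a log-Sobolev inequality [ABBD] and the mass gap of the hierarchical model [ABHZ]. Exact results for related models have been proved at free-fermion points [BW, MR].

### 1.3 New results

For $\kappa>0$ let
$$L_\kappa=-\partial_x^2+\kappa^2\big(e^{x/b}+e^{-bx}\big)\quad\text{on }L^2(\mathbb R),$$
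with eigenvalues $0<E_0<E_1<\cdots$. Let $\psi_\pm$ be the solutions of $(L_\kappa+\nu^2)\psi=0$ such that
$$\psi_+\sim(2\kappa)^{-1/2}e^{-\frac x{4b}-2b\kappa e^{x/2b}}\ \ (x\to+\infty),\qquad \psi_-\sim(2\kappa)^{-1/2}e^{\frac{bx}4-\frac{2\kappa}be^{-bx/2}}\ \ (x\to-\infty).$$
Put $W(\kappa,\nu)=\psi_+\psi_-'-\psi_+'\psi_-$.

**Theorem 1 (Zamolodchikov's conjecture).** *For $0<b\le1$, $\mu>0$ and $\nu\in\mathbb C$,*
$$Z(\mu,\nu)=W(\kappa,\nu),\qquad \kappa=\big(b^{1-b^2}\mu\big)^{1/(1+b^2)}. \tag{2}$$
*Moreover:*

(i) *$Z(\mu,\nu)=Z(\mu,0)\prod_{n\ge0}(1+\nu^2/E_n)$.*

(ii) *For fixed $\nu$, as $\mu\to\infty$,*
$$Z(\mu,\nu)=\exp\Big(-\frac{\Gamma(-\frac b{2Q})\,\Gamma(-\frac1{2bQ})}{2\sqrt\pi\,Q}\,\kappa\Big)\big(1+O(1/\kappa)\big).$$

(iii) *The joint law of $(M_+,M_-)$ is given by*
$$\mathbb E\exp\big(-\mu e^{bc}M_+-\mu e^{-bc}M_-\big)=2\int_{\mathbb R}W(\kappa,iP)\,e^{-2iPc}\,dP .$$

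By scaling, $\kappa$ is proportional to the length of the boundary at fixed physical coupling. So (ii) gives the exact free energy per unit length, and also the constant term.

For a partition $\lambda$, with boxes $(i,j)$ where $1\le j\le\lambda_i$, put
$$c_{ij}=(i-1)b+\frac{j-1}b,\qquad w_\lambda(u)=\prod_{(i,j)\in\lambda}\frac{u+c_{ij}}{u+c_{ij}+Q},\qquad S_b(u,v)=\sum_\lambda w_\lambda(u)w_\lambda(v).$$
The sum includes the empty partition.

**Theorem 2 (Cao–Le Doussal formula).** *For $0<b\le1$ and $\operatorname{Re}u,\operatorname{Re}v>-1/b$,*
$$\mathbb E\big[M_+^{-u/b}M_-^{-v/b}\big]=\Gamma(1+bu)\,\Gamma(1+bv)\,S_b(u,v), \tag{3}$$
*and both sides converge absolutely.*

For the extremes, let $\mathsf k$ be a smooth, even, positive definite function supported in $[-1,1]$, with $\mathsf k(0)=1$. Let $\hat{\mathsf k}(\xi)=\int\mathsf k(x)e^{-i\xi x}dx$. The function $\vartheta(\xi)=\frac1\pi\int_\xi^\infty\hat{\mathsf k}$ decreases from $1$ to $0$ on $[0,\infty)$. Cut the field off at frequency $e^t$ by setting
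$$X^t(\theta)=\sum_{k\ne0}\vartheta(|k|e^{-t})^{1/2}\zeta_ke^{ik\theta},\qquad \mathfrak m_t=2t-\tfrac32\log t .$$

**Theorem 3 (maximum and minimum).** *There is a constant $C_{\mathsf k}$ such that*
$$\big(\max X^t-\mathfrak m_t-C_{\mathsf k},\ -\min X^t-\mathfrak m_t-C_{\mathsf k}\big)$$
*converges in law as $t\to\infty$. The limit $(\xi_+,\xi_-)$ satisfies*
$$\mathbb E\,e^{-u\xi_+-v\xi_-}=\Gamma(1+u)^2\,\Gamma(1+v)^2\,S_1(u,v)\qquad(\operatorname{Re}u,\operatorname{Re}v>-1),$$
$$\mathbb P(\xi_+\le y_+,\ \xi_-\le y_-)=2\int_{\mathbb R}W\big(e^{-(y_++y_-)/4},iP\big)\,e^{iP(y_+-y_-)}\,dP.$$
*Here $b=1$, so $L_\kappa=-\partial_x^2+2\kappa^2\cosh x$ is the modified Mathieu operator.*

This is the law predicted in [CLD]. That paper uses a lattice field with a sharp Fourier cutoff, which I do not treat.

### 1.4 Method

Kupiainen, Rhodes and Vargas [KRV] obtain Ward identities for negative moments of chaos by combining Gaussian integration by parts, integration by parts in space, and symmetrization of a singular double integral.

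The sinh-Gordon model is not conformal, but each of its two exponentials defines a Liouville theory. We apply the argument of [KRV] to each one separately, in an arbitrary background field (§2). The resulting identities determine the whole Wiener chaos expansion of $M_\pm^{-u/b}$, up to normalization, as rational functions of $(u,b)$. Parseval's identity then joins the two theories (§3). Finally, the partitions with $m$ rows turn out to give the $m$-th term of a Volterra series for $W$ (§4).

## 2. Ward identities

Fix $0<b<1$ and $u>0$, and put $s=u/b$. For a real trigonometric polynomial $f=\sum_{k\ne0}f_ke^{ik\theta}$, define
$$m_k=\int e^{ik\theta+bf(\theta)}M_+(d\theta),\qquad G(f)=\mathbb E[m_0^{-s}].$$
For $k\neq0$ let $\partial_k$ be the Wirtinger derivative $\partial/\partial f_k$. Let $\partial_0$ denote multiplication by $-u$.

Since $|m_k|\le m_0$, we may differentiate under the expectation any number of times. For $k\in\mathbb Z$ and $j,l\ge1$,
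$$\partial_kG=-u\,\mathbb E[m_0^{-s-1}m_k],\qquad \partial_j\partial_lG=b\,\partial_{j+l}G+u(u+b)\,\mathbb E[m_0^{-s-2}m_jm_l]. \tag{4}$$

**Proposition 4.** *For every $k\ge1$,*
$$\Big[(kQ+u)\partial_k-\sum_{l=1}^{k-1}\partial_l\partial_{k-l}+\sum_{l\ne0}lf_l\,\partial_{k+l}\Big]G=0. \tag{5}$$

*Proof.* Let $m^r(d\theta)$ be the measure $e^{bf}M_+(d\theta)$ regularized at level $r$, and let $m_k^r=\int e^{ik\theta}m^r(d\theta)$. The density of $m^r$ is smooth, so integration by parts on the circle gives
$$\int e^{ik\theta}\big(ik+bf'+bX_r'\big)\,m^r(d\theta)=0 .$$
Multiply by $(m_0^r)^{-s-1}$, take expectations, and remove $X_r'$ by Gaussian integration by parts.

The covariance $C_r(\theta)=-2\log|1-r^2e^{i\theta}|$ is even. Thus $C_r'(0)=0$, and $X_r'(\theta)$ contracts only with $(m^r_0)^{-s-1}$. Write $z=e^{i\theta}$ and $z'=e^{i\theta'}$. Symmetrizing the resulting double integral gives
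$$i\,\mathbb E\Big[(m^r_0)^{-s-1}\Big(km^r_k+b\sum_llf_lm^r_{k+l}\Big)\Big]=b(u+b)\,\mathbb E\Big[(m^r_0)^{-s-2}\iint\frac{z^k-z'^k}2\,C_r'(\theta-\theta')\,m^r(d\theta)m^r(d\theta')\Big].$$

We have
$$C_r'(\theta)=\frac{-2r^2\sin\theta}{(1-r^2)^2+4r^2\sin^2(\theta/2)},\qquad |C_r'(\theta)|\le|\cot(\theta/2)|.$$
So the kernel in the double integral is bounded uniformly in $r$. Off the diagonal it converges locally uniformly to
$$-i\,\frac{z^k-z'^k}2\,\frac{z+z'}{z-z'}=-i\Big(\frac{z^k+z'^k}2+\sum_{l=1}^{k-1}z^lz'^{\,k-l}\Big).$$
Since $M_+$ has no atoms, the double integral converges in probability. Both random variables under the expectations are bounded by a constant times $(m_0^r)^{-s}$, which is uniformly integrable. Letting $r\uparrow1$, we get
$$\mathbb E\Big[m_0^{-s-1}\Big(km_k+b\sum_llf_lm_{k+l}\Big)\Big]+b(u+b)\,\mathbb E\Big[m_0^{-s-2}\Big(m_0m_k+\sum_{l=1}^{k-1}m_lm_{k-l}\Big)\Big]=0 .$$
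Multiply by $-u/b$ and use (4). The coefficient of $\partial_kG$ is $k/b+(u+b)+(k-1)b=kQ+u$, which gives (5). ∎

## 3. Proof of Theorem 2

For a partition $\sigma$ with $\ell(\sigma)$ parts, of which $d_k$ equal $k$, write
$$f_{\pm\sigma}=\prod_if_{\pm\sigma_i},\qquad \eta_\sigma=\mathbb E|\zeta_\sigma|^2=\prod_kd_k!\,k^{-d_k}.$$
Call a formal power series in $(f_k)_{k\ne0}$ *balanced* if it has the form
$$\sum_{N\ge0}G_N,\qquad G_N=\sum_{|\sigma|=|\tau|=N}a_{\sigma\tau}f_\sigma f_{-\tau}.$$
By rotation invariance, the Taylor series of $G$ at $0$ is balanced. By Proposition 4 it solves (5).

### 3.1 The Ward identities determine the series

The system (5) makes sense for all $(u,Q)\in\mathbb C^2$.

**Lemma 5.** *For each $N$ there is a polynomial $\Delta_N(u,Q)$, and there are rational functions $R_{\sigma\tau}(u,Q)$, $|\sigma|=|\tau|=N$, with denominator $\Delta_N$, such that:*

(a) *$\Delta_N(u,Q)\ne0$ when $u,Q>0$.*

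(b) *For every $Q\in\mathbb C$, the polynomial $\Delta_N(\cdot,Q)$ is not identically zero.*

(c) *If $\Delta_N(u,Q)\neq0$, every balanced solution of (5) has $a_{\sigma\tau}=G_0\,R_{\sigma\tau}(u,Q)$.*

*Proof.* For $N=0$ take $\Delta_0=R_{\emptyset\emptyset}=1$. Let $N\ge1$, and give $f_\sigma f_{-\tau}$ the bidegree $(|\sigma|,|\tau|)$. Multiply the $k$-th equation by $kf_k$, sum over $k\le N$, and take the part of bidegree $(N,N)$.

For $l<0$, the operator $f_kf_l\partial_{k+l}$ raises both degrees by $\min(k,|l|)\ge1$. The other terms preserve the bidegree. Hence $HG_N$ is a linear expression in $G_0,\dots,G_{N-1}$, with coefficients polynomial in $u$, where
$$H=\sum_{k\ge1}(kQ+u)\,kf_k\partial_k+\sum_{j,l\ge1}\big(jl\,f_jf_l\,\partial_{j+l}-(j+l)f_{j+l}\,\partial_j\partial_l\big).$$

The operator $H$ involves only the variables with positive index. It preserves $\mathcal F_N=\operatorname{span}\{f_\sigma:|\sigma|=N\}$. Set $\Delta_N=\prod_{n=1}^N\det H|_{\mathcal F_n}$. Induction and Cramer's rule give (c).

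On $\mathcal F_n$, the operator $H$ is $un$ plus an operator independent of $u$. This gives (b).

For the scalar product $\langle f_\sigma,f_\tau\rangle=\eta_\sigma\delta_{\sigma\tau}$, the adjoint of $\partial_k$ is $kf_k$. So the second sum in $H$ is antisymmetric. The first sum is positive definite on $\mathcal F_n$ when $u,Q>0$. Hence $H$ is invertible there, which gives (a). ∎

The combination $H$ is a form of the Calogero–Sutherland Hamiltonian. Its expression through Virasoro generators appears in [AMOS].

### 3.2 A trace identity

Define the rational function
$$T_N(u,v,b)=\sum_{|\sigma|=|\tau|=N}(-1)^{\ell(\sigma)+\ell(\tau)}\,\eta_\sigma\eta_\tau\,R_{\sigma\tau}(u,Q)\,R_{\tau\sigma}(v,Q).$$

**Lemma 6.** *As rational functions of $(u,v,b)$,* $\ T_N=\sum_{|\lambda|=N}w_\lambda(u)w_\lambda(v)$.

*Proof.* We evaluate $T_N$ at imaginary $b$, where the Jack expansion of [FLS, CLD] is valid.

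Let $g$ and $n\ge N$ be positive integers, and take $b=i\sqrt g$. Let $\langle\cdot\rangle_n$ be the average over $n$ points $z_j=e^{i\theta_j}$ with density proportional to $D=\prod_{i<j}|z_i-z_j|^{2g}$. Put
$$p_k=\sum_jz_j^k,\qquad \Phi=\exp\Big(b\sum_{k\ne0}f_kp_k\Big),\qquad G^{(n)}(f)=\langle\Phi\rangle_n .$$
The series $G^{(n)}$ is balanced and has constant term $1$.

Integrate the total derivative $\sum_j\partial_{\theta_j}(z_j^kD\Phi)$ over the torus, and use
$$\sum_{i\ne j}z_i^k\,\frac{z_i+z_j}{z_i-z_j}=(n-k)p_k+\sum_{l=1}^{k-1}p_lp_{k-l}.$$
This gives
$$\Big\langle\Big[kp_k+g(n-k)p_k+g\sum_{l=1}^{k-1}p_lp_{k-l}+b\sum_{l\neq0}lf_lp_{k+l}\Big]\Phi\Big\rangle_n=0 .$$
Here $g=-b^2$, and $\partial_k$ inserts $bp_k$. So $G^{(n)}$ solves (5) with $u=-bn$ and $Q=b+1/b$.

Let $J_\lambda$ be the Jack symmetric functions with parameter $1/g$, normalized to be orthonormal for the scalar product
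$$(p_\sigma,p_\tau)=\delta_{\sigma\tau}\,g^{-\ell(\sigma)}\prod_kk^{d_k}d_k!\,. \tag{6}$$
Write $J_\lambda[q]$ for the result of substituting $q_k$ for $p_k$. The Cauchy identity and the torus orthogonality relation [Mac, Ch. VI, (10.4), (10.35)–(10.37)] state that
$$\exp\Big(g\sum_{k\ge1}\frac{p_kq_k}k\Big)=\sum_\lambda J_\lambda(z)J_\lambda[q],\qquad \langle J_\lambda(z)J_{\tilde\lambda}(\bar z)\rangle_n=\delta_{\lambda\tilde\lambda}\prod_{(i,j)\in\lambda}\frac{n+(j-1)/g-(i-1)}{n+j/g-i},$$
the second for partitions with at most $n$ parts. Multiplying each numerator and denominator by $-b$ shows that the last product is $w_\lambda(-bn)$.

With $q_k^\pm=bkf_{\pm k}/g$, it follows that
$$G_N^{(n)}=\sum_{|\lambda|=N}w_\lambda(-bn)\,J_\lambda[q^+]\,J_\lambda[q^-]. \tag{7}$$

Take $n,n'$ large enough for Lemma 5(c) to apply at $u=-bn$ and $v=-bn'$. Then $T_N$ is the contraction of $G_N^{(n)}$ with $G_N^{(n')}$, pairing the positive variables of each with the negative variables of the other through the bilinear form
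$$(f_\sigma,f_{-\tau})=(-1)^{\ell(\sigma)}\eta_\sigma\delta_{\sigma\tau}.$$
Since $(bk/g)^2\cdot(-1/k)=k/g$, this form is exactly (6) in the variables $q^\pm$. So (7) and orthonormality give the claimed identity at $(-bn,-bn',b)$.

This holds for every $g$ and all large $n,n'$. After clearing denominators, the difference of the two sides is a polynomial vanishing at all these points. It is therefore zero. ∎

### 3.3 Parseval's identity

The Wick monomials $:\!\zeta_\sigma\zeta_{-\tau}\!:$ form an orthogonal basis of $L^2$, with squared norms $\eta_\sigma\eta_\tau$. The coefficients of $F(X)\in L^2$ in this basis are the Taylor coefficients of $f\mapsto\mathbb EF(X+f)$. This follows by expanding the Cameron–Martin density [Ja].

Let $b<1$ and $u>0$. Apply this fact to $F=M_+^{-u/b}$, for which $\mathbb EF(X+f)=G(f)$. By Proposition 4, Lemma 5 and (1),
$$M_+^{-u/b}=\Gamma(1+bu)\sum_{|\sigma|=|\tau|}R_{\sigma\tau}(u,Q):\!\zeta_\sigma\zeta_{-\tau}\!:\qquad\text{in }L^2. \tag{8}$$

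As $b\uparrow1$, the left side converges in probability. By (1) it is bounded in $L^4$, so it converges in $L^2$. Each $R_{\sigma\tau}$ is continuous at $Q=2$ by Lemma 5(a). Hence (8) also holds for $b=1$.

Replacing $X$ by $-X$ turns $M_+$ into $M_-$ and multiplies each Wick monomial by $(-1)^{\ell(\sigma)+\ell(\tau)}$. Parseval's identity gives
$$\mathbb E\big[M_+^{-u/b}M_-^{-v/b}\big]=\Gamma(1+bu)\Gamma(1+bv)\sum_NT_N(u,v,b).$$
By Lemma 6, this is (3) for $u,v>0$. In particular, the positive series $S_b(u,v)$ converges there.

To extend the range, let $u$ lie in a compact subset $K$ of $\{\operatorname{Re}u>-Q\}$. As $c\to\infty$,
$$\log\Big|\frac{u+c}{u+c+Q}\Big|=-\frac Qc+\frac{Q\operatorname{Re}u+Q^2/2}{c^2}+O(c^{-3}).$$
Take $u_0=1+\max_K|u|$. For all but finitely many boxes, the factor at $u$ is then smaller in modulus than the factor at $u_0$. So $|w_\lambda(u)|\le C_Kw_\lambda(u_0)$ for all $\lambda$. Thus $S_b$ converges absolutely and is holomorphic for $\operatorname{Re}u,\operatorname{Re}v>-Q$.

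Landau's theorem says that the Laplace transform of a positive measure is singular at any finite endpoint of its interval of convergence. Apply it in $u$ for fixed $v>0$, and then in $v$ for fixed real $u>-1/b$. The left side of (3) therefore converges in the stated range, and (3) holds there by analytic continuation. ∎

As a check, take $b<1$ and $u=v=-b$. Only one-row partitions contribute, so
$$S_b(-b,-b)={}_2F_1(-b^2,-b^2;1;1)=\frac{\Gamma(1+2b^2)}{\Gamma(1+b^2)^2}=\int_0^{2\pi}|1-e^{i\theta}|^{2b^2}\frac{d\theta}{2\pi}.$$
This agrees with the direct computation of $\mathbb E[M_+M_-]$.

## 4. The Wronskian as a sum over partitions

Let $\kappa(y)$ be the value of $\kappa$ in (2) for $\mu=e^{by/2}$.

**Proposition 7.** *Let $t>\nu\ge0$, and put $u=t+\nu$, $v=t-\nu$. Then*
$$2\pi\int_{\mathbb R}e^{ty}\,W(\kappa(y),\nu)\,dy=uv\,\Gamma(bu)\Gamma(u/b)\Gamma(bv)\Gamma(v/b)\,S_b(u,v). \tag{9}$$

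*Proof.* Put $\epsilon_1=1/b$, $\epsilon_2=b$ and $V_i(x)=\epsilon_i^2e^{\epsilon_ix}$. The definition of $\kappa(y)$ reads $e^y=(\kappa/\epsilon_1)^{2/\epsilon_1}(\kappa/\epsilon_2)^{2/\epsilon_2}$. So a translation of $x$ turns $(L_\kappa+\nu^2)\psi=0$ into
$$\psi''=\big(\nu^2+V_1(x)+V_2(y-x)\big)\psi. \tag{10}$$

The Bessel functions $\chi_i(x)=2K_{2\nu/\epsilon_i}(2e^{\epsilon_ix/2})$ are positive and decreasing, and solve $\chi_i''=(\nu^2+V_i)\chi_i$. As $x\to+\infty$,
$$\chi_i\sim\sqrt{\pi\epsilon_i}\;V_i^{-1/4}e^{-2\sqrt{V_i}/\epsilon_i},\qquad -\chi_i'/\chi_i\sim\sqrt{V_i}. \tag{11}$$
As $x\to-\infty$, both $\chi_i$ and $\chi_i'$ are $O(|x|e^{-\nu x})$.

In this section write $\hat\phi(\tau)=\int e^{\tau x}\phi(x)\,dx$ and $\omega(\tau)=\tau^2-\nu^2$. For $\tau>\nu$,
$$\hat\chi_i(\tau)=\frac1{\epsilon_i}\Gamma\Big(\frac{\tau+\nu}{\epsilon_i}\Big)\Gamma\Big(\frac{\tau-\nu}{\epsilon_i}\Big),\qquad \epsilon_i^2\,\hat\chi_i(\tau+\epsilon_i)=\omega(\tau)\hat\chi_i(\tau). \tag{12}$$

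**Step 1: a positive series.** Set $h_0=1$ and
$$h_m(x)=\int_x^\infty\!\!\int_{x'}^\infty\frac{\chi_1(x'')^2}{\chi_1(x')^2}\,V_2(-x'')\,h_{m-1}(x'')\,dx''dx' .$$
The ratio in the integrand is at most $1$. By induction,
$$0\le h_m\le\frac{e^{-m\epsilon_2x}}{m!^2},\qquad 0\le-h_m'\le m\epsilon_2\,\frac{e^{-m\epsilon_2x}}{m!^2}. \tag{13}$$
For $m\ge1$, the functions $\phi_m=\chi_1h_m$ satisfy
$$\phi_m''=(\nu^2+V_1)\phi_m+V_2(-x)\phi_{m-1}. \tag{14}$$
Hence $\Psi_+=\sum_{m\ge0}e^{m\epsilon_2y}\phi_m$ is a positive decreasing solution of (10), with $\Psi_+\sim\chi_1$ at $+\infty$.

Put $\chi(x)=\chi_2(y-x)$. The same construction at the other end gives a solution $\Psi_-=\chi h$, with $h\to1$ and $h'\to0$ at $-\infty$. By (11), $\Psi_+$ and $\Psi_-$ are the translates of $\sqrt{2\pi\epsilon_1}\,\psi_+$ and $\sqrt{2\pi\epsilon_2}\,\psi_-$. Their Wronskian is therefore $2\pi W$. By (13), it is continuous in $y$.

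**Step 2: an integral for $W$.** Let $\mathcal J=\Psi_+\chi'-\Psi_+'\chi$. Then $\mathcal J'=-V_1\Psi_+\chi$ and $\mathcal J(+\infty)=0$. Also
$$2\pi W=h\mathcal J+h'\Psi_+\chi,\qquad 0\le\Psi_+\chi\le\mathcal J\,\chi/\chi'.$$
Since $\chi/\chi'\to0$ at $-\infty$, we get $\mathcal J(-\infty)=2\pi W$. Thus
$$2\pi W=\int_{\mathbb R}V_1(x)\,\Psi_+(x)\,\chi_2(y-x)\,dx .$$

Set $A=\omega\hat\chi_1\hat\chi_2$ and $r_m=\hat\phi_m/\hat\chi_1$. Insert the series for $\Psi_+$. Tonelli's theorem and (12) give
$$2\pi\int e^{ty}W\,dy=\sum_{m\ge0}\epsilon_1^2\,\hat\phi_m(t+\epsilon_1+m\epsilon_2)\,\hat\chi_2(t+m\epsilon_2)=\sum_{m\ge0}A(t+m\epsilon_2)\,r_m(t+\epsilon_1+m\epsilon_2). \tag{15}$$

**Step 3: a recursion.** We have $r_0=1$. For $m\ge1$ and $\tau>\nu+m\epsilon_2$, the bound (13) gives $r_m(\tau)\le\hat\chi_1(\tau-m\epsilon_2)/\hat\chi_1(\tau)$. This is finite, and tends to $0$ as $\tau\to\infty$.

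For such $\tau$, multiply (14) by $e^{\tau x}$ and integrate by parts. There are no boundary terms, by (13). Dividing by $\omega(\tau)\hat\chi_1(\tau)$ gives
$$r_m(\tau)=r_m(\tau+\epsilon_1)+\rho(\tau)\,r_{m-1}(\tau-\epsilon_2),\qquad \rho(\tau)=\frac{\epsilon_2^2\,\hat\chi_1(\tau-\epsilon_2)}{\omega(\tau)\hat\chi_1(\tau)}.$$
Therefore
$$r_m(\tau)=\sum_{j\ge0}\rho(\tau+j\epsilon_1)\,r_{m-1}(\tau+j\epsilon_1-\epsilon_2).$$
Iterating in $m$,
$$r_m(t+\epsilon_1+m\epsilon_2)=\sum_{\lambda_1\ge\dots\ge\lambda_m\ge1}\ \prod_{i=1}^m\rho(t+\lambda_i\epsilon_1+i\epsilon_2). \tag{16}$$

**Step 4: the weights.** By (12),
$$\frac{\rho(\tau+\epsilon_1)}{\rho(\tau)}=\frac{\omega(\tau-\epsilon_2)}{\omega(\tau+\epsilon_1)},\qquad A(\tau)\rho(\tau)=A(\tau-\epsilon_2).$$
The first relation gives
$$\rho(t+\lambda_i\epsilon_1+i\epsilon_2)=\rho(t+i\epsilon_2)\prod_{j=1}^{\lambda_i}\frac{\omega(t+c_{ij})}{\omega(t+c_{ij}+Q)}.$$
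The second gives
$$A(t+m\epsilon_2)\prod_{i=1}^m\rho(t+i\epsilon_2)=A(t).$$
Finally, $\omega(t+c)=(u+c)(v+c)$. By (16), the $m$-th term of (15) is therefore
$$A(t)\sum_{\ell(\lambda)=m}w_\lambda(u)w_\lambda(v).$$
Since $A(t)=uv\,\Gamma(bu)\Gamma(u/b)\Gamma(bv)\Gamma(v/b)$, summing over $m$ proves (9). ∎

## 5. Proof of Theorem 1

**Properties of $Z$.** Let $F(c)=\mathbb E\exp(-\mu e^{bc}M_+-\mu e^{-bc}M_-)$. The inequality $e^{-x}\le(s/x)^s$ and (1) give, for every $s>0$,
$$F(c)\le(s/\mu)^s\,\Gamma(1+b^2s)\,e^{-sb|c|}. \tag{17}$$
So $Z$ is continuous in $\mu$ and entire in $\nu$. It is even in $\nu$ by the symmetry $X\to-X$. Taking $s=(2|\nu|+1)/b$ gives $\log|Z|\le C(1+|\nu|)\log(2+|\nu|)$. Hence $Z$ has order at most $1/2$ as a function of $\nu^2$.

**Properties of $W$.** Put $V(x)=e^{x/b}+e^{-bx}$. We use the Liouville–Green theorem [Ol, Ch. 6, Thm 2.1]. It gives solutions
$$V^{-1/4}e^{\mp\kappa\int\sqrt V}(1+\varepsilon_\pm),\qquad \varepsilon_\pm(\pm\infty)=0,$$
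in which $|\varepsilon_\pm|$ and $|\varepsilon_\pm'|/(2\kappa\sqrt V)$ are at most
$$\exp\Big(\frac1{2\kappa}\int_{\mathbb R}\big|V^{-1/4}(V^{-1/4})''-\nu^2V^{-1/2}\big|\,dx\Big)-1 .$$
The integral is finite, so this bound is $O(1/\kappa)$ as $\kappa\to\infty$. The iteration that constructs these solutions converges locally uniformly in $\nu^2$. Thus $W$ is entire in $\nu^2$.

**Proof of (2).** Let $t>\nu\ge0$. In $\int e^{ty}Z(e^{by/2},\nu)\,dy$ change variables to $y_\pm=y/2\pm c$. The Jacobian is $1$, and $ty+2\nu c=uy_++vy_-$. Hence
$$2\pi\int e^{ty}Z(e^{by/2},\nu)\,dy=b^{-2}\,\Gamma(u/b)\Gamma(v/b)\,\mathbb E\big[M_+^{-u/b}M_-^{-v/b}\big].$$
By Theorem 2, this equals the right side of (9).

So $Z(e^{by/2},\nu)$ and $W(\kappa(y),\nu)$ are positive continuous functions of $y$ with the same finite Laplace transform for all $t>\nu$. They are therefore equal. Analytic continuation extends (2) to all $\nu\in\mathbb C$.

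**Proof of (i).** The Wronskian vanishes exactly when $-\nu^2$ is an eigenvalue of $L_\kappa$. At such a point $\psi_\pm$ are proportional real eigenfunctions. The standard identity $\partial W/\partial(\nu^2)=\int\psi_+\psi_-$ then shows that the zero is simple. Since the order in $\nu^2$ is less than $1$, Hadamard's factorization theorem gives (i).

**Proof of (ii).** With our normalization,
$$\psi_+=(2\kappa)^{-1/2}V^{-1/4}\exp\Big(-2b\kappa e^{x/2b}+\kappa\int_x^\infty\big(\sqrt{V(x')}-e^{x'/2b}\big)dx'\Big)(1+\varepsilon_+),$$
and similarly for $\psi_-$. Computing the Wronskian at $x=0$ gives $W=e^{-\kappa I}(1+O(1/\kappa))$, where
$$I=\int_{\mathbb R}\big(e^{x/2b}+e^{-bx/2}-\sqrt V\big)\,dx=\frac1Q\int_0^\infty w^{-a-1}\big(1+\sqrt w-\sqrt{1+w}\big)\,dw,\qquad a=\frac b{2Q}.$$
Insert the identity
$$1+\sqrt w-\sqrt{1+w}=\frac1{2\sqrt\pi}\int_0^\infty(1-e^{-s})(1-e^{-ws})\,s^{-3/2}ds$$
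and integrate in $w$, then in $s$. This gives $I=\Gamma(-a)\Gamma(a-\frac12)/(2\sqrt\pi Q)$. Since $a-\frac12=-\frac1{2bQ}$, this is (ii).

**Proof of (iii).** The $n$-th derivative of $F$ is bounded by a constant times the function $F$ with $\mu$ replaced by $\mu/2$. By (17), $F$ is a Schwartz function. Fourier inversion of (2) gives (iii). ∎

## 6. Proof of Theorem 3

We show that the two extremes become conditionally independent. The conditioning on coarse scales follows Madaule [Ma].

Let $U_t$ be the centred Gaussian field on the circle with independent increments in $t$ and covariance $2\int_0^t\mathsf k(e^s\theta)\,ds$ at distance $|\theta|\le\pi$. Let $\bar U_t$ be its average over the circle, and let $B$ be an independent copy of the smooth field $X^0$.

Comparing Fourier coefficients shows that $X^t$ has the law of $B+U_t-\bar U_t$. It also gives $\operatorname{Var}(\bar U_t-\bar U_l)=O(e^{-l})$ for $t\ge l$. We realize $X$ as $B+U_\infty-\bar U_\infty$.

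Let $\tilde U_t$ be the field on the line with the same covariance formula. It has the same law as $U_t$ on arcs of length at most $\pi$. Put $g(a)=ae^{-a}$. We use three known results.

**(A)** [DRSV] Almost surely, $\max(\pm U_l-2l)\to-\infty$, and the measures $(2l\mp U_l)e^{\pm U_l-l}d\theta$ converge weakly to finite measures $D_\pm$.

**(B)** [APS, Po] As $b\uparrow1$, the chaos measure of $\pm bU_\infty$, divided by $1-b$, converges weakly in probability to a positive constant times $D_\pm$. Since $B-\bar U_\infty$ is smooth, it follows that for a deterministic $C_0>0$,
$$\int e^{\pm(B-\bar U_\infty)}dD_\pm=C_0M_\pm\qquad(b=1).$$

**(C)** [Ma, Prop. 1.2, with a constant barrier] Let $\mathcal E_I(a)=\{\max_I\tilde U_t\ge\mathfrak m_t+a\}$. There is $C_*>0$ such that, for every interval $I$ with $|I|\ge1$,
$$\mathbb P(\mathcal E_I(a))=(C_*|I|+o(1))\,g(a), \tag{18}$$
where first $t\to\infty$ and then $a\to\infty$.

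**Step 1: short intervals.** Estimate (18) also holds for $I=[0,\delta]$ with $\delta<1$. For the lower bound, use $\mathcal E_{[-1,\delta]}=\mathcal E_{[-1,0]}\cup\mathcal E_I$. For the upper bound, use $\mathcal E_I\subset\mathcal E_{[-1,\delta]}\cap\mathcal E_{[0,1+\delta]}$ and inclusion–exclusion. Inclusion–exclusion also gives
$$\mathbb P\big(\mathcal E_{[-3,0]}(a)\cap\mathcal E_{[0,3]}(a)\big)=o(g(a)). \tag{19}$$

**Step 2: reduction to local events.** Fix $y_\pm\in\mathbb R$ and put
$$a^\pm(\theta)=2l+y_\pm\mp(B+U_l-\bar U_l)(\theta),\qquad \Lambda=C_*C_0\big(e^{-y_+}M_++e^{-y_-}M_-\big).$$
Let $\mathcal N$ be the event that $\pm(U_t-U_l)<\mathfrak m_{t-l}+a^\pm$ everywhere, for both signs. We will show that $\mathbb P(\mathcal N)\to\mathbb Ee^{-\Lambda}$.

Fix $\delta\in(0,1)$, take $l$ with $2\pi e^l/\delta\in\mathbb N$, and cut the circle into arcs $I_j$ of length $\delta e^{-l}$. Limits are taken in the order $t\to\infty$, $l\to\infty$, $\delta\to0$.

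Let $a_j^\pm$ be the minimum of $a^\pm$ on $I_j$ for all $j$, or else the maximum for all $j$. Define
$$\mathcal E_j^\pm=\Big\{\max_{I_j}\pm(U_t-U_l)\ge\mathfrak m_{t-l}+a_j^\pm\Big\}.$$
The event that no $\mathcal E_j^\pm$ occurs is contained in $\mathcal N$ for the first choice. It contains $\mathcal N$ for the second.

Condition on $B$ and $(U_s)_{s\le l}$. The field $(U_t-U_l)(e^{-l}\cdot)$ is locally a copy of $\tilde U_{t-l}$, and $\min_ja_j^\pm\to\infty$ by (A). By Step 1, the conditional probabilities of the events $\mathcal E_j^\pm$ satisfy, uniformly in $j$,
$$p_j^\pm=(C_*\delta+o(1))\,g(a_j^\pm).$$

**Step 3: the expected number of events.** Since $|g'|\le g$ on $[1,\infty)$, for large $l$ we have
$$\Big|\delta\sum_jg(a_j^\pm)-e^l\int g(a^\pm)\,d\theta\Big|\le\delta\int g(a^\pm)\,|\partial_\theta a^\pm|\,d\theta. \tag{20}$$
By (A) and (B), $e^l\int g(a^\pm)\,d\theta\to C_0e^{-y_\pm}M_\pm$.

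The integral on the right of (20) is tight in $l$. To see this, take the sign $+$. By (A), the event that $U_s<2s+K$ for all $s$ and $\theta$ has probability close to $1$ when $K$ is large. On that event and for large $l$, the integral is at most a tight random factor times
$$\int(K+2l-U_l)\,e^{U_l-l}\,\mathbf 1\{U_s(\theta)<2s+K\ \ \forall s\le l\}\,\big(1+e^{-l}|U_l'|\big)\,d\theta .$$
Because $\mathsf k$ is even, $e^{-l}U_l'(\theta)$ is independent of $(U_s(\theta))_s$. Its variance is bounded in $l$. The product of the other three factors is a martingale with mean $K$. So this integral has expectation $O(K)$, which proves tightness.

It follows that $\sum_{j,\pm}p_j^\pm\to\Lambda$ in probability.

**Step 4: Poisson approximation.** Call two events neighbours if their arcs are within distance $e^{-l}$. Each event has $O(1/\delta)$ neighbours, counting itself. It is conditionally independent of the family of all its non-neighbours.

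By the Chen–Stein bound [AGG, Thm 1], the conditional probability that no event occurs differs from $\exp(-\sum p_j^\pm)$ by at most $\beta_1+\beta_2$. Here $\beta_1$ sums the products of the probabilities of neighbouring events, and $\beta_2$ sums the probabilities of intersections of distinct neighbours.

For fixed $\delta$, we have $\beta_1\to0$, because $\max p_j^\pm\to0$ and $\sum p_j^\pm$ is tight.

For neighbours of the same sign, apply (19) at the lower of the two levels. Their intersection has probability $o(g(a_j^\pm)+g(a_{j'}^\pm))$. These pairs contribute $o(1)$ to $\beta_2$.

For neighbours of opposite signs, the Gaussian supremum bound gives $\max|U_l'|\le e^ll^{2/3}$ with probability tending to $1$. Then
$$a_j^++a_{j'}^-\ge4l-3l^{2/3}-O(1)\ge3l .$$
So one of the two events has probability $O(le^{-3l/2})$. There are $O(e^l/\delta^2)$ such pairs, so they also contribute $o(1)$. This proves $\mathbb P(\mathcal N)\to\mathbb Ee^{-\Lambda}$.

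**Conclusion.** The event $\mathcal N$ says that $\pm(B+U_t-\bar U_l)<2l+\mathfrak m_{t-l}+y_\pm$ everywhere. Now $2l+\mathfrak m_{t-l}-\mathfrak m_t\to0$, the variance of $\bar U_t-\bar U_l$ is $O(e^{-l})$, and $\mathbb Ee^{-\Lambda}$ is continuous in $y_\pm$. Hence the convergence in Theorem 3 holds with $C_{\mathsf k}=\log(C_*C_0)$, and
$$\mathbb P(\xi_+\le y_+,\ \xi_-\le y_-)=\mathbb E\exp\big(-e^{-y_+}M_+-e^{-y_-}M_-\big).$$
Theorem 1(iii) with $b=1$ gives the stated distribution function.

Equivalently, $e^{-\xi_\pm}=\mathbf e_\pm/M_\pm$ jointly in law, where $\mathbf e_\pm$ are standard exponential variables independent of each other and of $X$. Theorem 2 then gives the stated Laplace transform. ∎
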